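\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dt}{\frac{d}{dt}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fs}{\mathfrak{s}}

\begin{document}

\title{The Time Dependent Gross-Pitaevskii Equation in Two Dimensions: Hard Cores, Bounded Energy and the Optimal Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

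\begin{abstract}
We derive the two-dimensional Gross-Pitaevskii equation from the dynamics of $N$ bosons for every nonnegative, spherically symmetric interaction whose range tends to zero and whose scattering length $a_N$ is such that $N/|\ln a_N|$ converges. Hard discs are included. Apart from condensation, the initial state is only required to have bounded energy per particle. For $H^2$ condensates we prove a stability estimate that is linear in the initial trace distance and in the initial excess energy. In the exponential scaling it gives convergence of the reduced density matrix in trace norm at the rate $1/N$, and we show that this rate is optimal.
\end{abstract}

\noindent\textbf{MSC class:} 35Q55, 35Q40, 81V70\\
\textbf{Keywords:} Gross-Pitaevskii equation, hard discs, rate of convergence

\tableofcontents

\section{Introduction}

We study the motion of a condensate of $N$ bosons in the plane. The state of the gas is a normalized symmetric function $\Psi_t\in L^2(\R^{2N})$ which solves $i\partial_t\Psi_t=H_V\Psi_t$, where
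\[
H_V=K_V+\sum_{j=1}^NA_t(x_j),\qquad K_V=-\sum_{j=1}^N\Delta_j+\sum_{i<j}V(x_i-x_j).
\]
The pair potential $V=V_N:\R^2\to[0,\infty]$ is measurable and spherically symmetric, and it vanishes for $|x|>R_N$, where $R_N\le1/2$. Its scattering length $a_N$ is defined by
\begin{equation}\label{scat}
\frac{4\pi}{\ln(1/a_N)}=\fs(V):=\inf\Big\{\int_{|x|<1}2|\nabla f|^2+V|f|^2\ :\ f=1\text{ on }|x|=1\Big\}.
\end{equation}
We assume that $b_N:=N\fs(V_N)$ stays bounded. The two standard examples are the following.
\begin{itemize}
\item $V_N(x)=e^{2N}w(e^Nx)$ with $0\ne w\ge0$ compactly supported. Then $a_N$ is a constant multiple of $e^{-N}$ and $b_N=4\pi+O(1/N)$. If $w=\infty$ on a disc and $w=0$ elsewhere, this is a gas of hard discs.
\item $V_N(x)=N^{-1+2\beta}W(N^\beta x)$ with $\beta>0$ and $W\ge0$ bounded and compactly supported. Then $b_N=\|W\|_1+O(\ln N/N)$.
\end{itemize}
Let $\gamma_\Psi=\Tr_{2,\dots,N}|\Psi\ra\la\Psi|$. If $\gamma_{\Psi_0}\approx|\phi_0\ra\la\phi_0|$ and $b_N\approx b$, one expects $\gamma_{\Psi_t}\approx|\phi_t\ra\la\phi_t|$, where
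\begin{equation}\label{GP}
i\partial_t\phi_t=(-\Delta+A_t+b|\phi_t|^2)\phi_t=:h\phi_t .
\end{equation}

Jeblick, Leopold and Pickl \cite{JLP} proved this for both examples, going beyond the case $\beta<3/4$ of \cite{KSS}. They assume that $w$ is bounded, that $\phi_t\in H^3$, and that the energy per particle converges to the Gross-Pitaevskii energy. Their rate is $N^{-\delta}$ for some $\delta>0$. Reichmann \cite{R} has obtained a norm approximation for all $\beta$ and for ranges $e^{-N^\kappa}$, $\kappa<1/4$. He allows a small attractive part and confining potentials, and assumes that the excitations have bounded total kinetic energy. For an anyon gas in the exponential scaling, Lee and Triay \cite{LT} obtained the trace norm rate $\sqrt{\ln N/N}$, for $H^4$ data with the correct energy. Ground states are treated in \cite{LSY,CCS}.

In three dimensions, Erd\H os, Schlein and Yau \cite{ESY} derived the Gross-Pitaevskii equation for regular potentials and bounded energy per particle. Rates were given in \cite{P3,BdOS,BS,BK}. The sharp results \cite{BS,BK} bound the number of excitations, which gives $N^{-1/2}$ in trace norm. The trace norm rate $1/N$ is known in the mean-field scaling \cite{CLS}. We are not aware of an earlier derivation of the time dependent equation for hard cores.

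In this paper we treat all the potentials described above, remove the assumption that the energy converges, and obtain the optimal trace norm rate. The proof rests on three observations.

First, $a_N$ is exponentially small. We can therefore replace the part of $V$ inside a disc of radius $N^{-1300}$ by a soft potential with the same scattering data, and change $\Psi_t$ by only $O(1/N)$ in norm. Auxiliary soft potentials also appear in \cite{JLP}, and norm resolvent limits of planar many-body operators at fixed $N$ are studied in \cite{GH}. What we need is a comparison of the full evolutions which is uniform in the core and polynomial in $N$.

Second, a logarithmic weight in the counting method of Pickl \cite{P1} makes bounded energy sufficient. We borrow the idea of such a weight from the theory of transport equations \cite{CDL}.

Third, we correct observables by pair terms, as in \cite{P3,JLP,BK}. We apply this not only to the number of excitations but also to the off-diagonal part of $\gamma_{\Psi_t}$. Two terms of size $\ln N/N$ then cancel, because $b_N$ contains the second Born correction.

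\section{Main result}

Let $A\in C^1(\R,L^\infty(\R^2,\R))$. The operator $K_V$ is defined by its quadratic form on $\{\Psi\in H^1:\int\sum_{i<j} V(x_i-x_j)|\Psi|^2<\infty\}$. It is self-adjoint in the closure of this space, and we extend resolvents by zero to the orthogonal complement. Define
\[
\cE_V(\Psi)=\frac1N\la\Psi,H_V\Psi\ra,\qquad
\cE^{GP}(\phi)=\int|\nabla\phi|^2+A_t|\phi|^2+\frac b2|\phi|^4 ,
\]
and
\[
\cT(t)=\Tr\big|\gamma_{\Psi_t}-|\phi_t\ra\la\phi_t|\big|,\quad
X(t)=\cE_{V_N}(\Psi_t)-\cE^{GP}(\phi_t),\quad
\eta_N=\frac1N+R_N^2+|b_N-b| .
\]
We write $X_+=\max\{X,0\}$.

\begin{theorem}\label{main}
Let $V_N$ be as in the introduction, let $0\le b,b_N\le\bar b$, and let $T>0$. Let $\Psi_0$ be normalized, symmetric and of finite energy, and let $\|\phi_0\|=1$.
\begin{enumerate}
\item Let $R_N\to0$, $b_N\to b$ and $\phi_0\in H^1$. If $\sup_N\cE_{V_N}(\Psi_0)<\infty$ and $\cT(0)\to0$, then $\sup_{0\le t\le T}\cT(t)\to0$ as $N\to\infty$.
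\item Let $\phi_0\in H^2$. There is a constant $C$, depending only on $T$, $A$, $\bar b$ and $\|\phi_0\|_{H^2}$, such that
\[
\sup_{0\le t\le T}\cT(t)\le C\big(\cT(0)+X_+(0)+\eta_N\big).
\]
\item Let $\phi_0\in H^2$, $b>0$ and $\eta_N=O(1/N)$. There exist initial states with $\cT(0)+X_+(0)=O(1/N)$. For every such sequence of states and every $t\ge0$,
\[
0<\liminf_{N\to\infty}N\cT(t)\le\limsup_{N\to\infty}N\cT(t)<\infty .
\]
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark:}
\begin{enumerate}
\item Part (a) contains both cases of the main theorem of \cite{JLP}. The condition $\phi_0\in H^1$ already follows from the other assumptions, by lower semicontinuity of the kinetic energy.
\item In the first example, hard discs included, $\eta_N=O(1/N)$ with $b=4\pi$. In the second example one may take $b=b_N$ in (b), and then $\eta_N=O(N^{-1}+N^{-2\beta})$.
\item Let $V_N$ be bounded and $\Psi_0=\phi_0^{\otimes N}$. In the first example this state has energy per particle of order $N$. Still, the conclusion of (a) holds, and (b) holds with right hand side $C(\eta_N+\ln N/N)$; see Section \ref{secopt}.
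\item We do not know whether the energy bound in (a), or the term $X_+(0)$ in (b), can be dropped altogether.
\end{enumerate}

\section{Organization of the proof}

We use the projectors of \cite{P1}, together with operators which create a pair of excitations.

\begin{definition}
Let $\|\phi\|=1$, $p=|\phi\ra\la\phi|$ and $q=1-p$. Lower indices show the variables on which an operator acts. For symmetric $\Psi$ set
\[
\alpha=\|q_1\Psi\|^2,\qquad\Psi^\perp=(1-p_1p_2)\Psi,\qquad p_1p_2\Psi=\phi(x_1)\phi(x_2)\chi(x_3,\dots,x_N).
\]
For $\kappa\in L^2(\R^4)$ set $\tilde\kappa=q_1q_2\kappa$ and
\[
B^\kappa=|\kappa\ra\la\phi\otimes\phi|,\qquad S_\kappa=\frac1{N-1}\sum_{j=2}^NB^\kappa_{1j},\qquad
\Pi(\kappa)=\la\Psi,B_{12}^{\tilde\kappa}\Psi\ra=\la q_1\Psi,S_{\tilde\kappa}\Psi\ra .
\]
\end{definition}

The functional $\Pi$ is linear, and it is unchanged if the two arguments of $\kappa$ are exchanged. For normalized $\Psi$ we have $1-2\alpha\le\|\chi\|^2\le1$. Decomposing $\gamma_\Psi-p$ with respect to $p$ and $q$ gives
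\begin{equation}\label{trace}
2\alpha\le\cT\le2\alpha+2\|q\gamma_\Psi\phi\|\le4\sqrt\alpha .
\end{equation}
The proof is arranged as follows.
\begin{enumerate}
\item Section \ref{secpre} collects general bounds.
\item Section \ref{secmic} reduces the problem to a soft potential.
\item Section \ref{secpro} deduces the Theorem from a few lemmas.
\item Section \ref{secest} proves these lemmas.
\end{enumerate}

\section{Preliminaries}\label{secpre}

\begin{notation}
We write $\|\cdot\|$ for $L^2$ norms, $\la O\ra=\la\Psi,O\Psi\ra$, $\rho=|\phi|^2$ and $\Lambda=(1-\Delta)^{1/2}$. For a pair potential, $w_{ij}=w(x_i-x_j)$. For $\kappa\in L^2(\R^4)$, $\|\kappa\|_\op\le\|\kappa\|$ is the norm of the integral operator with kernel $\kappa$. Constants $C$ and terms $O(\cdot)$ are uniform in $N$ and $t\in[0,T]$. Since $\cT\le2$, we may assume that $N$ is large. Adding a constant to $A$, we may assume $A_t\ge0$ on $[0,T]$.
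\end{notation}

We use the standard well-posedness theory for \eqref{GP}, see \cite{Caz}, and the energy identities
\begin{equation}\label{energyid}
\dt\cE_V(\Psi_t)=\Tr\dot A_t\gamma_{\Psi_t},\qquad\dt\cE^{GP}(\phi_t)=\Tr\dot A_tp .
\end{equation}
We also use the Strichartz estimate: for an interval $I$ and $t_0\in I$,
\begin{equation}\label{str}
\|\psi\|_{L^4(I\times\R^2)}\le C\big(\|\psi_{t_0}\|+\|(i\partial_t+\Delta)\psi\|_{L^1(I,L^2)}\big).
\end{equation}

\begin{lemma}\label{reg}
If $\phi_0\in H^1$, then $\|\phi_t\|_{H^1}+\int_0^T\|\phi_\tau\|_\infty^4d\tau\le C$. If $\phi_0\in H^2$, then $\|\phi_t\|_{H^2}+\|\dot\phi_t\|\le C$.
\end{lemma}
\begin{proof}
The $H^1$ bound follows from \eqref{energyid}, and it implies $\|(i\partial_t+\Delta)\phi_t\|\le C$. We use the short time argument of \cite{KT}. Let $\phi^{(j)}$, $j\ge0$, be the Littlewood-Paley pieces of $\phi$. On a time interval of length $2^{-j}$, \eqref{str} bounds the $L^4$ norm of $\phi^{(j)}$ by $C2^{-j}$. Summing over the intervals and using Bernstein's inequality, we get $\|\phi^{(j)}\|_{L^4_tL^\infty_x}\le C2^{-j}2^{j/4}2^{j/2}$, which is summable.

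For the last claim, differentiation of \eqref{GP} gives $\dt\|\dot\phi\|\le\|\dot A\|_\infty+2b\|\phi\|_\infty^2\|\dot\phi\|$. Now use Gr\"onwall's lemma and $\|\Delta\phi\|\le\|\dot\phi\|+C$.
\end{proof}

The next lemma is a version of the symmetrization argument of \cite{P3,JLP}.

\begin{lemma}\label{pair}
Let $\Psi$ be symmetric with $\|\Psi\|\le1$, and let $\kappa,\kappa'\in L^2(\R^4)$.
\begin{enumerate}
\item If $q_2\kappa=\kappa$ and $q_2\kappa'=\kappa'$, then
\[
\la S_\kappa\Psi,S_{\kappa'}\Psi\ra=\frac{\la\kappa,\kappa'\ra}{N-1}\|\chi\|^2+r,\qquad|r|\le\|\kappa\|_\op\|\kappa'\|_\op\,\alpha ,
\]
and $r\ge0$ if $\kappa=\kappa'$.
\item $|\Pi(\kappa)|\le\|\kappa\|\sqrt{\alpha/(N-1)}+\|\kappa\|_\op\,\alpha$.
\item If $\|\Psi\|=1$, then $|\la\Psi^\perp,\kappa\otimes\chi\ra|\le C\|\kappa\|(\cT+1/N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The diagonal terms of the double sum give the first summand. Each off-diagonal term equals $\la E',E\ra$, where
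\[
E(x,Y)=\int\overline{\kappa(x,y)}\chi(y,Y)\,dy
\]
and $E'$ is formed in the same way from $\kappa'$. Since $q_2\kappa=\kappa$, we may replace $\chi$ by $q_y\chi$. Thus $\|E\|\le\|\kappa\|_\op\sqrt\alpha$.

(b) This follows from (a) and the Cauchy-Schwarz inequality.

(c) Write $\kappa=c\,\phi\otimes\phi+g\otimes\phi+\phi\otimes g'+\tilde\kappa$ with $g,g'\perp\phi$. The first term does not contribute and the last is covered by (b). With $J=|g\ra\la\phi|$, the second gives
\[
\la J_1p_2\ra=\Tr J(\gamma_\Psi-p)-\la q_2\Psi,J_1q_2\Psi\ra=O(\|g\|\cT).
\]
The third is treated in the same way.
\end{proof}

\begin{lemma}\label{ring}
Let $w\ge0$ be spherically symmetric and supported in $|x|\le1$. As forms on $L^2(\R^2)$:
\begin{enumerate}
\item $w\le C\big(\int w(x)\ln\frac2{|x|}dx\big)\Lambda^2$.
\item If $w=0$ for $|x|<r$, then $w\le Cr^{-1}\|w\|_1\Lambda^{3/2}$.
\end{enumerate}
\end{lemma}
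\begin{proof}
For $r\le1\le r'\le2$ we have, in polar coordinates,
\[
|\psi(r,\theta)|^2\le2|\psi(r',\theta)|^2+2\ln\frac2r\int_0^2|\partial_\tau\psi(\tau,\theta)|^2\tau\,d\tau .
\]
Averaging over $r'$ and $\theta$ gives (a). A circle consists of four graphs of slope at most one over the coordinate axes. Since $H^{3/4}(\R)\subset L^\infty(\R)$, the arc length integral of $|\psi|^2$ over any circle is at most $C\|\psi\|_{H^{3/4}}^2$. This gives (b).
\end{proof}

\section{Microscopic structure in two dimensions}\label{secmic}

\subsection{The scattering state}

Let $V$ be bounded. The infimum in \eqref{scat} is attained by a positive, spherically symmetric function $f$ which is nondecreasing in $|x|$. It solves $-2\Delta f+Vf=0$, and $\fs(V)=\int Vf=4\pi f'(1)$; see \cite[Appendix C]{LSSY}. By Newton's theorem, the mean of $\ln|y-y'|$ over the circle $|y'|=r$ is $\ln\max\{|y|,r\}$. Hence, for $|y|\le1$,
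\begin{equation}\label{newton}
f(y)=1-\frac1{4\pi}\int\ln\frac1{|y-y'|}\,(Vf)(y')\,dy'\ \ge\ 1-\frac{\fs(V)}{4\pi}\ln\frac1{|y|}.
\end{equation}
Fix $\ell=N^{-1300}$. We may assume $R_N\ge\ell$. If $\fs(V)\le\bar b/N$, then $f\ge1/2$ for $|y|\ge\ell/2$, and therefore
\begin{equation}\label{outer}
\int_{|y|\ge\ell/2}V\le2\bar b/N .
\end{equation}

\subsection{Softening the potential}

\begin{definition}\label{defU}
For bounded $V$, let $U=V$ on $|x|\ge\ell$, $U=\lambda$ on $\ell/2\le|x|<\ell$, and $U=0$ elsewhere. Choose $\lambda\ge0$ so that the scattering states of $U$ and $V$ have the same logarithmic derivative at $|x|=\ell$.
\end{definition}

Such a $\lambda$ exists, since the logarithmic derivative for $U$ is continuous in $\lambda$, vanishes at $\lambda=0$, and tends to infinity with $\lambda$. The two scattering states agree for $|x|\ge\ell$. Thus $\fs(U)=\fs(V)$, and $\|U\|_1\le2\bar b/N$ by \eqref{outer}.

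\begin{lemma}\label{resolvent}
For bounded $V$ with $\fs(V)\le\bar b/N$,
\begin{equation}\label{res}
\|(K_U+1)^{-1}-(K_V+1)^{-1}\|_\op\le CN^{-12},
\end{equation}
where $C$ depends only on $\bar b$.
\end{lemma}

The proof is in Section \ref{secres}. Since $C$ does not depend on $\|V\|_\infty$, we can pass to hard cores.

\begin{proposition}\label{soft}
For every $V=V_N$ as in Theorem \ref{main} there is a bounded, spherically symmetric $U\ge0$, supported in $\ell/2\le|x|\le R_N$, with $\|U\|_1\le2\bar b/N$ and $0\le\fs(V)-\fs(U)\le N^{-2}$, which has the following property. Let $(W,W')$ be $(V,U)$ or $(U,V)$. For each normalized symmetric $\Psi_0$ with $\cE_W(\Psi_0)\le C$ there is a normalized symmetric $\Psi'_0\in D(K_{W'})$ such that
\[
\cE_{W'}(\Psi_0')\le\cE_W(\Psi_0)+C/N,\qquad\sup_{0\le t\le T}\|\Psi'_t-\Psi_t\|\le C/N .
\]
Here $\Psi_t$ evolves with $H_W$ and $\Psi_t'$ with $H_{W'}$.
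\end{proposition}
\begin{proof}
Fix $N$, let $V^{(n)}=\min\{V,n\}$, and let $U^{(n)}$ be given by Definition \ref{defU}. Weak compactness in $H^1$ and monotone convergence show that $\fs(V^{(n)})\uparrow\fs(V)$. By the monotone convergence theorem for closed forms, which need not be densely defined \cite{S}, $(K_{V^{(n)}}+1)^{-1}\to(K_V+1)^{-1}$ strongly. By \eqref{outer}, a subsequence of $U^{(n)}$ converges in $L^1$. By Lemma \ref{ring}(b), $(K_{U^{(n)}}+1)^{-1}$ is Cauchy in norm along it. Hence \eqref{res} holds, with twice the constant, for $U=U^{(n)}$ and a large $n$.

Let $L=N^5$, $\mathcal R=(H_W+L)^{-1}$ and $\mathcal R'=(H_{W'}+L)^{-1}$. With $Q=\sum_jA_t(x_j)+L-1$, the resolvent identity gives
\[
\mathcal R-\mathcal R'=(1-\mathcal R'Q)\big[(K_W+1)^{-1}-(K_{W'}+1)^{-1}\big](1-Q\mathcal R).
\]
Thus $L^2\|\mathcal R-\mathcal R'\|_\op\le CN^{-2}$. At time zero set $\Omega=L\mathcal R'\Psi_0$. Since $0\le L\mathcal R'\le1$, both $\la\Omega,H_{W'}\Omega\ra$ and $L\|\Psi_0-\Omega\|^2$ are bounded by
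\[
L\la\Psi_0,(1-L\mathcal R')\Psi_0\ra\le\la\Psi_0,H_W\Psi_0\ra+CN^{-2}.
\]
So $\Psi_0'=\Omega/\|\Omega\|$ has the required energy, and $\|\Psi_0'-\Psi_0\|\le CN^{-2}$.

We have $\|L\,\partial_t\mathcal R\|_\op\le CN/L$ and $\mathcal RH_W\Psi_t=(1-L\mathcal R)\Psi_t$, and likewise with primes. Therefore
\[
\dt\la L\mathcal R'\Psi'_t,L\mathcal R\Psi_t\ra=iL^2\la\Psi_t',(\mathcal R-\mathcal R')\Psi_t\ra+O(N/L)=O(N^{-2}).
\]
By \eqref{energyid}, $\|(1-L\mathcal R)\Psi_t\|^2\le CN/L=CN^{-4}$, and likewise with primes. Hence $\la\Psi'_t,\Psi_t\ra=1+O(N^{-2})$.
\end{proof}

Set $v=(N-1)U$. Lemma \ref{ring}(a) gives
\begin{equation}\label{vbound}
\|v\|_1\le C,\qquad v_{12}\le C\ln N\,\Lambda_1^2 .
\end{equation}
By \eqref{newton}, the scattering state of $U$ is $1+O(\ln N/N)$ on the support of $U$. Inserting \eqref{newton} into $\fs(U)=\int Uf$, we get
\begin{equation}\label{born}
\|v\|_1=b_N+\frac I{N-1}+O\Big(\frac1N\Big),\qquad I=\frac1{4\pi}\iint v(y)v(y')\ln\frac1{|y-y'|}\,dy\,dy' ,
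\end{equation}
with $0\le I\le C\ln N$.

\section{Proof of the Theorem}\label{secpro}

In (b) we may assume $X_+(0)\le1$ and $\eta_N\le1$. Replacing $\Psi$ by $\Psi'$ changes $\cT$ by at most $2\|\Psi-\Psi'\|$. By Proposition \ref{soft}, it therefore suffices to prove (a) and (b) for the evolution generated by $H_U$, with $\Psi_0\in H^2$. From now on $\Psi_t$, $\cT$ and $X$ refer to this evolution.

\subsection{Proof for bounded energy}

By \eqref{energyid}, $\|\Lambda_1\Psi_t\|+\|\sqrt{v_{12}}\Psi_t\|\le C$. Let $\Psi^{(n)}$ be the function of $N-n$ variables obtained by contracting $\Psi_t$ with $\phi_t^{\otimes n}$, so that $\|\Psi^{(n)}\|^2=\la p_1\cdots p_n\ra$. In the time derivative of this quantity, interactions among the particles $1,\dots,n$ are controlled by $\|\sqrt{v_{12}}p_1\|_\op\le C\|\phi\|_\infty$. By symmetry,
\begin{equation}\label{hier}
\dt\|\Psi^{(n)}\|^2=-2n\operatorname{Im}\la\Psi^{(n-1)},(v_{12}-b\rho_1)p_1\Psi^{(n-1)}\ra+O\Big(\frac{n^2\|\phi\|_\infty}N\Big).
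\end{equation}

\begin{lemma}\label{smear}
Under the assumptions of Theorem \ref{main}(a), let $\Phi$ be a symmetric function of $N'\ge N/2$ variables with $\|\Phi\|\le1$ and $\|\Lambda_1\Phi\|\le C$. For $0<\epsilon<1/2$,
\begin{multline*}
|\operatorname{Im}\la\Phi,(v_{12}-b\rho_1)p_1\Phi\ra|\le C(1+\|\phi\|_\infty^2)\\
\times\Big(\|q_1\Phi\|^2+\sqrt{\ln(1/\epsilon)}\,\|q_1\Phi\|\,\|\Lambda_1q_1q_2\Phi\|+\epsilon^{1/4}+o(1)\Big).
\end{multline*}
Here $C$ does not depend on $\epsilon$, and $o(1)\to0$ as $N\to\infty$ at fixed $\epsilon$, uniformly in $t$ and $\Phi$.
\end{lemma}

The proof is in Section \ref{secsmear}. The quantities on the right telescope:
\begin{align*}
\|q_1\Psi^{(n)}\|^2&=\|\Psi^{(n)}\|^2-\|\Psi^{(n+1)}\|^2,\\
\|\Lambda_1q_1q_2\Psi^{(n)}\|^2&=\|\Lambda_1q_1\Psi^{(n)}\|^2-\|\Lambda_1q_1\Psi^{(n+1)}\|^2 .
\end{align*}
So their sums over $n$ are bounded by $C$. Fix $M\ge2$ and take $\epsilon=M^{-4}$. Then \eqref{hier}, Lemma \ref{smear} and the Cauchy-Schwarz inequality give
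\[
\dt\sum_{n=1}^M\frac{1-\|\Psi^{(n)}\|^2}n\le C(1+\|\phi_t\|^2_\infty)\big(\sqrt{\ln M}+o(1)\big).
\]
Moreover $\alpha\le1-\|\Psi^{(n)}\|^2\le n\alpha$. Integrating in time and using Lemma \ref{reg}, we find
\[
\alpha(t)\ln M\le M\alpha(0)+C\sqrt{\ln M}+o(1).
\]
Let $N\to\infty$ and then $M\to\infty$. By \eqref{trace}, this proves part (a).

\subsection{Proof of the rate}

\subsubsection{Correcting the observables}

Let now $\phi_0\in H^2$. Define
\[
u=v*\rho-b\rho,\qquad\mu=\int\rho\,(v*\rho),\qquad Z_{ij}=v_{ij}-(v*\rho)(x_i)-(v*\rho)(x_j)+\mu .
\]
Then $p_1Z_{12}p_1=p_2Z_{12}p_2=0$, and
\begin{equation}\label{split}
H_U=\sum_j(h_j+u_j)+\frac1{N-1}\sum_{i<j}Z_{ij}-\frac{N\mu}2 .
\end{equation}

\begin{definition}
A function $g\in C^1([0,T],L^2)$ is called admissible if $\|g_t\|+\|\dot g_t\|_{H^{-2}}\le C$. With $G=(m^2-\Delta_1-\Delta_2)^{-1}$ set
\[
\sigma_g=\tfrac12v_{12}(g\otimes\phi+\phi\otimes g),\qquad\kappa_g=-G\sigma_g,\qquad s=\sigma_\phi,\qquad k=\kappa_\phi .
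\]
We fix $m\ge2$, independent of $N$, so that $\|k\|_\op\le1/8$; see Lemma \ref{kernels}. Finally set
\[
\Xi=q_1\Psi-S_{\tilde k}\Psi,\qquad\cV=\|\sqrt{v_{12}}\,q_1q_2\Psi\|^2,\qquad\cD=\|\nabla_1\Xi\|^2+\cV+\cT+\eta_N .
\]
\end{definition}

Thus $\Xi$ is the part of $q_1\Psi$ which is not due to pair correlations. The next two lemmas are proved in Sections \ref{secder} and \ref{secen}.

\begin{lemma}\label{deriv}
\begin{enumerate}
\item $\dt\alpha=2\operatorname{Im}\Pi(s)+O(\cD)$.
\item Let $\psi_t=e^{it\Delta}\psi_0$ with $\psi_0\in H^2$ and $\|\psi_0\|=1$. Then $g=q\psi$ is admissible, and
\[
\dt\la q\gamma_\Psi\phi,\psi\ra=i\Pi(\sigma_g)+i\la\phi,ug\ra+O\big((1+\|\psi_t\|_4)\cD\big).
\]
The constants do not depend on $\psi_0$.
\item For admissible $g$ we have $\|\kappa_g\|\le C$ and
\[
\dt\Pi(\kappa_g)=-i\Pi(\sigma_g)-i\la\phi,ug\ra+O(\cD).
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{energy}
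For every normalized symmetric $\Psi\in H^2$,
\[
X\le C\cD\qquad\text{and}\qquad\cD\le C(X_++\cT+\eta_N).
\]
\end{lemma}

\subsubsection{The Gr\"onwall estimate}

Since $\la\phi,u\phi\ra$ is real, Lemma \ref{deriv}(a) and (c) give $\dt(\alpha-2\operatorname{Re}\Pi(k))=O(\cD)$. By Lemma \ref{pair}(b), $|\Pi(k)|\le\alpha/4+C/N$. Hence
\begin{equation}\label{alphat}
\alpha(t)\le C\Big(\cT(0)+\eta_N+\int_0^t\cD\Big).
\end{equation}
Lemma \ref{deriv}(b) and (c) give
\[
\dt\big(\la q\gamma_\Psi\phi,\psi\ra+\Pi(\kappa_g)\big)=O\big((1+\|\psi_t\|_4)\cD\big).
\]
Here $|\Pi(\kappa_g)|\le C(\alpha+1/N)$, and $\int_0^T\|\psi_t\|_4^2\,dt\le C$ by \eqref{str}. We integrate in time and take the supremum over $\psi_0$, which bounds $\|q\gamma_{\Psi_t}\phi_t\|$. With \eqref{alphat} and \eqref{trace} we obtain
\[
\cT(t)\le C(\cT(0)+\eta_N)+C\Big(\int_0^t\cD^2\Big)^{1/2}.
\]
Further $|\dot X|\le C\cT$ by \eqref{energyid}. Lemma \ref{energy} now yields
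\[
\cD(t)^2\le C\big(\cT(0)+X_+(0)+\eta_N\big)^2+C\int_0^t\cD^2 .
\]
By Gr\"onwall's lemma,
\begin{equation}\label{Dbound}
\cT(t)\le\cD(t)\le C\big(\cT(0)+X_+(0)+\eta_N\big).
\end{equation}
This proves part (b).

\subsection{Optimality}\label{secopt}

\emph{Existence of the initial states.} We use a number conserving pair state in the spirit of \cite{GA}. At time zero, let $\Psi$ be the normalization of
\[
\prod_{i<j}\Big(1+\frac{B^{\tilde k}_{ij}}{N-1}\Big)\phi^{\otimes N}.
\]
The product of two of the operators $B_{ij}^{\tilde k}$ vanishes if they share an index, so they all commute. Hence $\Psi=(1+S_{\tilde k})\Psi'$ with $\Psi'=p_1\Psi'$ and $S_{\tilde k}^2=0$. It follows that $q_1\Psi=S_{\tilde k}\Psi$, that is, $\Xi=0$.

Lemma \ref{pair}(a) gives $\alpha\le C/N+\alpha/64$. The number of excited particles in $\Psi$ is even, so $q\gamma_\Psi\phi=0$ and $\cT\le C/N$. Next,
\[
q_1q_2\Psi=\frac1{N-1}\Big(\tilde k\otimes\chi+\sum_{j\ge3}B^{\tilde k}_{1j}q_2\Psi\Big),
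\]
and Lemma \ref{kernels}(a) gives $\sqrt\cV\le C(\ln N/N+\sqrt\alpha)$. Thus $\cD\le C\eta_N$, and $X\le C\eta_N$ by Lemma \ref{energy}. Proposition \ref{soft} with $(W,W')=(U,V)$ turns $\Psi$ into the required state for $V$.

\emph{The lower bound.} Suppose $N\cT(t)\to0$ along a subsequence for the original evolution. Passing to $H_U$ changes $\|q_1\Psi_t\|$ by $O(1/N)$, so $N\alpha(t)\to0$ also there. By \eqref{Dbound}, $N\|\nabla_1\Xi\|^2\le C$. Let $P_M$ project onto $|\nabla_1|\le M$. Lemma \ref{pair}(a) gives
\[
\|\chi\|^2\|P_M\nabla_1\tilde k\|^2\le N\|P_M\nabla_1S_{\tilde k}\Psi\|^2\le2N\big(M^2\alpha+\|\nabla_1\Xi\|^2\big)\le C+o(1),
\]
with $C$ independent of $M$. By Lemma \ref{kernels}(b), we may replace $\tilde k$ by $k$ on the left. As $v\to b\delta$, formula \eqref{fourier} below shows that $\hat k$ converges pointwise to a nonzero multiple of
\[
\frac{\widehat{\phi^2}(\xi_1+\xi_2)}{m^2+|\xi_1|^2+|\xi_2|^2}.
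\]
By Fatou's lemma and $M\to\infty$, $|\xi_1|$ times this function is square integrable. But the $\xi_1$ integral at fixed $\xi_1+\xi_2$ diverges logarithmically. This contradiction proves part (c).

\emph{Product states.} We have $\cE_U(\phi_0^{\otimes N})=\cE^{GP}(\phi_0)+\frac12\la\phi_0,u\phi_0\ra$. The last term is bounded for $\phi_0\in H^1$, and it is $O(\eta_N+\ln N/N)$ for $\phi_0\in H^2$, by \eqref{uapprox} below. Proposition \ref{soft} gives a state at distance $O(1/N)$ from $\phi_0^{\otimes N}$ to which the Theorem applies. Unitarity then proves Remark (c). A similar argument is used in \cite{LT}.

\section{Rigorous estimates}\label{secest}

\subsection{Comparison of the resolvents}\label{secres}

We prove Lemma \ref{resolvent}. Put $Y=U-V$, which is supported in $|x|\le\ell$. We use that, for bounded $w\ge0$, the Trotter formula gives the pointwise bound
\begin{equation}\label{dom}
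|(1-\Delta+w)^{-1}F|\le(1-\Delta)^{-1}|F|.
\end{equation}

\paragraph{Two particles.} Let $\mathfrak h_V=-2\Delta+V$ on $L^2(\R^2)$. We claim that
\begin{equation}\label{two}
\|(\mathfrak h_U+1)^{-1}Y(\mathfrak h_V+1)^{-1}\|_\op\le C\ell^{1/2}.
\end{equation}
Let $\|(\mathfrak h_V+1)\psi\|\le1$ and $\|(\mathfrak h_U+1)\psi'\|\le1$. By rotation invariance we may treat radial functions and functions with vanishing angular mean separately.

In the radial case, \eqref{dom} gives $\|\psi\|_\infty+\|\psi'\|_\infty\le C$. Let $f$ be the scattering state of $V$, and let $\nu=\ell\,\partial_rf(\ell)/f(\ell)$. Green's formula gives
\[
\int_{|x|<\ell}f\,\mathfrak h_V\psi=-4\pi f(\ell)\,(\ell\partial_r\psi-\nu\psi)(\ell).
\]
Since $f\le f(\ell)$ on the disc, $(\ell\partial_r\psi-\nu\psi)(\ell)=O(\ell)$. By Definition \ref{defU}, the same holds for $\psi'$ with the same $\nu$. Hence
\[
\la\psi',Y\psi\ra=\int_{|x|<\ell}\big(\overline{\mathfrak h_U\psi'}\,\psi-\overline{\psi'}\,\mathfrak h_V\psi\big)+4\pi\ell\big(\overline{\partial_r\psi'}\,\psi-\overline{\psi'}\,\partial_r\psi\big)(\ell)=O(\ell).
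\]

For vanishing angular mean we have Hardy's inequality $\|\psi/|x|\|\le\|\nabla\psi\|$. Apply it to $\omega\psi$, where $\omega=\max\{|x|,\ell\}^{-1/2}$. Since $V\ge0$,
\[
2\Big\|\frac{\omega\psi}{|x|}\Big\|^2\le\operatorname{Re}\la\omega^2\psi,\mathfrak h_V\psi\ra+2\|\psi\nabla\omega\|^2\le1+\frac12\Big\|\frac{\omega\psi}{|x|}\Big\|^2 .
\]
So the $L^2$ norm of $\psi$ on $|x|\le2\ell$ is $O(\ell^{3/2})$, and the same is true for $\psi'$. For any smooth bounded real function $\tau$ with bounded derivatives,
\begin{equation}\label{flux}
\la\psi',Y\tau\psi\ra=\la\mathfrak h_U\psi',\tau\psi\ra-\la\tau\psi',\mathfrak h_V\psi\ra-2\int\nabla\tau\cdot\big(\overline{\nabla\psi'}\,\psi-\overline{\psi'}\,\nabla\psi\big).
\end{equation}
Take $\tau=1$ on $|x|\le\ell$ and $\tau=0$ on $|x|\ge2\ell$, with $|\nabla\tau|\le C/\ell$. The right side is $O(\ell^{1/2})$, which proves \eqref{two}.

\paragraph{$N$ particles.} We work on all of $L^2(\R^{2N})$ and replace $V$ by $U$ in one pair at a time. Let
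\[
K=-\Delta+V_{12}+\sum_{i<j,\ (i,j)\ne(1,2)}w^{ij}_{ij},\qquad K'=K+Y_{12},
\]
where each $w^{ij}$ is $U$ or $V$. Since $N^6\ell^{1/72}\le N^{-12}$, it suffices to prove
\begin{equation}\label{onepair}
|\la\Psi',Y_{12}\Psi\ra|\le CN^4\ell^{1/72}\quad\text{if }\|(K+1)\Psi\|\le1,\ \|(K'+1)\Psi'\|\le1 .
\end{equation}
Let $r=\ell^{1/36}$. Take a smooth $0\le\theta\le1$ with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$, and set
\[
\zeta=\prod_{j\ge3}\theta\Big(\frac{|x_j-x_1|}r\Big)\theta\Big(\frac{|x_j-x_2|}r\Big),\qquad
\tau=\Big(1-\theta\Big(\frac{|x_1-x_2|}r\Big)\Big)(1-\zeta^2).
\]
Then $Y_{12}=\zeta Y_{12}\zeta+Y_{12}\tau$. Moreover $|\nabla\zeta|+|\nabla\tau|\le CN/r$ and $|\Delta\zeta|\le CN^2/r^2$.

On the support of $\tau$, both $x_2$ and some $x_j$ with $j\ge3$ lie within $4r$ of $x_1$. By \eqref{dom}, $|\Psi|$ is dominated by a function $\Theta$ with $\|(1-\Delta)\Theta\|\le1$. Use H\"older's inequality and $H^2(\R^4)\subset L^8(\R^4)$ in the variables $(x_2,x_j)$. This bounds the $L^2$ norm of $\Psi$ on the support of $\tau$ by $CN^{1/2}r^{3/2}$, and likewise for $\Psi'$. The analogue of \eqref{flux} for $K,K'$ gives
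\begin{equation}\label{triple}
|\la\Psi',Y_{12}\tau\Psi\ra|\le CN^{3/2}r^{1/2}.
\end{equation}

Let $K_0,K_0'$ arise from $K,K'$ by deleting the interactions of particles $1,2$ with the others. Then $K_0$ is the sum of $\mathfrak h_V$, acting on $x_1-x_2$, and a nonnegative operator in the remaining coordinates. The same holds for $K_0'$ with $\mathfrak h_U$. By \eqref{two},
\[
E=(K_0+1)^{-1}-(K_0'+1)^{-1}=(K_0'+1)^{-1}Y_{12}(K_0+1)^{-1}
\]
has norm at most $C\ell^{1/2}$ on $L^2$. As a map from $H^{-1}$ to $H^1$ it has norm at most $2$. By interpolation, its norm from $H^{-3/4}$ to $H^{3/4}$ is at most $C\ell^{1/8}$. Now
\[
(K_0+1)\zeta\Psi=\zeta(K+1)\Psi-[\Delta,\zeta]\Psi-(K-K_0)\zeta\Psi .
\]
On the support of $\zeta$, the deleted potentials are only evaluated at distances at least $r$. By \eqref{outer} and Lemma \ref{ring}(b), their sum acts there as a map from $H^{3/4}$ to $H^{-3/4}$ of norm at most $C/r$. Thus $\|(K_0+1)\zeta\Psi\|_{H^{-3/4}}\le CN^2r^{-2}$, and likewise with primes. We conclude that
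\[
|\la\zeta\Psi',Y_{12}\zeta\Psi\ra|=|\la(K_0'+1)\zeta\Psi',E(K_0+1)\zeta\Psi\ra|\le CN^4r^{-4}\ell^{1/8}.
\]
Together with \eqref{triple}, this is \eqref{onepair}. \qed

\subsection{Smoothing the soft potential}\label{secsmear}

We prove Lemma \ref{smear}. Let $v^\epsilon$ be constant on the disc $|x|\le\epsilon$ and zero outside, with integral $b$. Put $w=v-v^\epsilon$ and $\vartheta=1-10^{-4}$.

Write $p_1\Phi=\phi(x_1)\Phi^{(1)}(x_2,\dots,x_{N'})$. By symmetry, $w_{12}$ may be replaced in $\la\Phi,w_{12}p_1\Phi\ra$ by its average over the $N'-1$ partners of particle $1$. Use the product estimate $\|\overline\Phi\phi\|_{H^\vartheta}\le C\|\Phi\|_{H^1}\|\phi\|_{H^1}$ in the variable $x_1$, and expand the squared $H^{-\vartheta}$ norm of the average. This gives
\[
|\la\Phi,w_{12}p_1\Phi\ra|^2\le\frac CN\|w\|^2_{H^{-\vartheta}}+C|\la\Phi^{(1)},\Gamma(x_2-x_3)\Phi^{(1)}\ra|,
\]
where $\Gamma(z)=\la w,w(\cdot-z)\ra_{H^{-\vartheta}}$.

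Since $|\int v\psi|^2\le\|v\|_1\int v|\psi|^2$, Lemma \ref{ring} gives $\|v\|_{H^{-1}}^2\le C\ln N$ and $\|v\|^2_{H^{-3/4}}\le C/\ell$. By interpolation, $\|v\|^2_{H^{-\vartheta}}\le CN^{0.52}\ln N$. So the first term is $o(1)$.

The second term is at most $C\|\Gamma\|$, because $H^1\subset L^4$. By \eqref{born}, $v\to b\delta$, and dominated convergence gives
\[
\|\Gamma\|^2\le C\int\frac{\min\{1,\epsilon|\xi|\}^4}{(1+|\xi|^2)^{2\vartheta}}\,d\xi+o(1)\le C\epsilon+o(1).
\]
Also $\|b\rho-v^\epsilon*\rho\|\le C\epsilon^{1/2}\|\rho\|_{H^{1/2}}\le C\epsilon^{1/2}$. Up to the errors allowed in the lemma, we may therefore replace $v_{12}-b\rho_1$ by $Z^\epsilon=v^\epsilon_{12}-(v^\epsilon*\rho)(x_1)$.

Since $p_2Z^\epsilon p_2=0$,
\[
\operatorname{Im}\la\Phi,Z^\epsilon p_1\Phi\ra=\operatorname{Im}\Pi(v^\epsilon_{12}\,\phi\otimes\phi)+\operatorname{Im}\la q_1\Phi,Z^\epsilon p_1q_2\Phi\ra ,
\]
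with $\Pi$ formed from $\Phi$. By Lemma \ref{pair}(b), the first term is bounded by $C\|\phi\|_\infty^2\|q_1\Phi\|^2+C\|\phi\|_\infty\epsilon^{-1}N^{-1/2}$. The second is bounded by
\[
C\|\phi\|_\infty\big\|\sqrt{v^\epsilon_{12}}\,q_1q_2\Phi\big\|\,\|q_1\Phi\|+C\|\phi\|_\infty^2\|q_1\Phi\|^2 .
\]
Finally, $v^\epsilon_{12}\le C\ln(1/\epsilon)\Lambda_1^2$ by Lemma \ref{ring}(a). \qed

\subsection{Estimates on the pair kernels}

From here on $\phi_0\in H^2$. In particular $\|\phi\|_\infty\le C$, the commutator $[\Delta,q]$ is bounded, and $q$ is bounded on $H^a$ for $|a|\le2$.

\begin{lemma}\label{kernels}
Let $g$ be admissible and $\kappa=\kappa_g$.
\begin{enumerate}
\item $\|\Lambda_1^{1/2}\kappa\|+\sup_x\|\kappa(x,\cdot)\|\le C$ and $\|\sqrt{v_{12}}\kappa\|+|\la s,\kappa\ra|\le C\ln N$. The same bounds hold for $\tilde\kappa$, and $\la s,\tilde\kappa\ra=\la s,\kappa\ra+O(1)$.
\item $\|k\|_\op\le Cm^{-2}$ with $C$ independent of $m$, and
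\[
\|\Lambda_1k\|_\op+\|\Lambda_1\tilde k\|_\op+\|\Lambda_1(k-\tilde k)\|\le C.
\]
\item Let $\kappa'$ be the restriction of $\dot\kappa$ to momenta $|\xi_1|\ge|\xi_2|$. Then $\|\Lambda_1^{-1}\kappa'\|+|\la\tilde k,\kappa'\ra|\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $P=\xi_1+\xi_2$. The Fourier transform of $v_{12}\,f\otimes f'$ is
\begin{equation}\label{fourier}
\frac1{2\pi}\int v(y)\,e^{i\xi_2\cdot y}\,\big(f\,f'(\cdot-y)\big)^{\wedge}(P)\,dy .
\end{equation}
Multiplication by an $H^2$ function is bounded on $H^2$, $L^2$ and $H^{-2}$, and $L^1\subset H^{-2}$. By Minkowski's inequality we get $|\hat s|\le F_0(P)$, $|\hat\sigma_g|\le F_1(P)$ and $|\partial_t\hat\sigma_g|\le F_2(P)$, where
\[
\|(1+|P|^2)F_0\|+\|F_1\|+\|(1+|P|^2)^{-1}F_2\|\le C .
\]
In particular $\|F_0\|_1\le C$. We also use, for $a>1$,
\begin{equation}\label{int}
\int(1+|\xi_1|^2+|P-\xi_1|^2)^{-a}d\xi_1\le C(1+|P|^2)^{1-a}.
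\end{equation}

(a) The first bound follows from \eqref{int} with $a=3/2$. Next, $\|\kappa(x,\cdot)\|$ is bounded by the $L^2(d\xi_2)$ norm of $C\int F_1(P)(|P|^2+|\xi_2|^2)^{-1}dP$. This integral operator is bounded on $L^2(\R^2)$, by Schur's test with the weight $|P|^{-1}$. By \eqref{vbound}, $\|\sqrt{v_{12}}G\sqrt{v_{12}}\|_\op\le C\ln N$. Together with $\|\sqrt{v_{12}}\,g\otimes\phi\|\le C$, this gives the two logarithmic bounds. The statements on $\tilde\kappa$ follow from $\|\phi\|_\infty\le C$, $\|\sqrt{v_{12}}p_1\|_\op\le C$ and $\|s-\tilde s\|\le C$.

(b) Schur's test and $\|F_0\|_1\le C$ bound $\|k\|_\op$ and $\|\Lambda_1k\|_\op$. Now write $k-\tilde k=p_1k+q_1p_2k$ and use $\|\Lambda_1p_2k\|\le\|\Lambda_1k\|_\op$.

(c) Estimate \eqref{int} with $a=3$ bounds $\|\Lambda_1^{-1}\kappa'\|$, and with $a=2$ it bounds $\la k,\kappa'\ra$. Part (b) allows us to replace $k$ by $\tilde k$.
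\end{proof}

The next lemma is the cancellation mentioned in the introduction.

\begin{lemma}\label{cancel}
We have $\|u\|_\infty\le C$ and $\|u\|^2\le C\eta_N$. For $\|g\|\le C$,
\[
\frac{\la s,G\sigma_g\ra}{N-1}=\la\phi,ug\ra+O(\eta_N).
\]
\end{lemma}
\begin{proof}
The first bound is clear. Since $v$ is even and $\rho\in H^2$, we have $\|v*\rho-\|v\|_1\rho\|\le CR_N^2$. By \eqref{born},
\begin{equation}\label{uapprox}
\Big\|u-\frac I{N-1}\rho\Big\|\le C\eta_N .
\end{equation}
This gives the second bound. It remains to show $\la s,G\sigma_g\ra=I\int\rho\,\overline\phi g+O(1)$.

Use the coordinates $y=x_1-x_2$ and $z=(x_1+x_2)/2$, and write $s=v(y)f_y(z)$ and $\sigma_g=v(y)f^g_y(z)$. Then $\|f_y\|_{H^2}+\|f_y^g\|\le C$. At total momentum $P$, the kernel of $G$ in the variable $y$ is $\frac1{4\pi}\mathsf K_0(\omega|y-y'|)$. Here $\omega^2=m^2/2+|P|^2/4$ and $\mathsf K_0$ is the modified Bessel function. For $r\le1\le\omega$ one has $|\mathsf K_0(\omega r)-\ln(1/r)|\le C(1+\ln\omega)$. Hence
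\[
\la s,G\sigma_g\ra=\frac1{4\pi}\iint v(y)v(y')\ln\frac1{|y-y'|}\,\la f_y,f^g_{y'}\ra\,dy\,dy'+O(1).
\]
Shifting $z$ so that only the factors $\phi$ are translated, we find $\la f_y,f_{y'}^g\ra=\int\rho\,\overline\phi g+O(|y|+|y'|)$. By Newton's theorem, the error contributes at most $C\int v(y)|y|\ln(1/|y|)\,dy\le C$.
\end{proof}

\subsection{Estimates on the time derivatives}\label{secder}

We prove Lemma \ref{deriv}. Put $\|\Omega\|_{(j)}=\|\sqrt{1+v_{1j}}\,\Omega\|$. Then $|\la\Omega,Z_{1j}\Omega'\ra|\le C\|\Omega\|_{(j)}\|\Omega'\|_{(j)}$. The operators $\sqrt{v_{1j}}p_1$ and $\sqrt{v_{1j}}p_j$ are bounded, and $p_1Z_{1j}=p_1Z_{1j}q_1$. Therefore
\begin{equation}\label{basic}
\|(1-p_1p_j)\Psi\|_{(j)}+\|q_1\Psi\|_{(j)}+\|p_1Z_{1j}\Psi\|\le C\sqrt\cD .
\end{equation}
Since $\Lambda_1^aS_\kappa=S_{\Lambda_1^a\kappa}$, Lemmas \ref{pair}(a) and \ref{kernels}(a) give
\begin{equation}\label{half}
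\|\Lambda_1\Xi\|+\|\Lambda_1^{1/2}q_1\Psi\|\le C\sqrt\cD .
\end{equation}
We also note that $Z_{12}\,\phi\otimes\phi=\tilde s$ and $\dot q+i[h,q]=0$.

\paragraph{Proof of (a).} By \eqref{split}, $\dot\alpha=2\operatorname{Im}\la q_1\Psi,(u_1+Z_{12})\Psi\ra$. The term with $u$ is at most $2\sqrt\alpha\,\|u\phi\|\le C\cD$. By \eqref{basic},
\[
\la q_1\Psi,Z_{12}\Psi\ra=\Pi(s)+\la q_1\Psi,Z_{12}\Psi^\perp\ra=\Pi(s)+O(\cD).
\]

\paragraph{Proof of (b).} We have $\|\dot\psi\|_{H^{-2}}\le1$ and $\|\phi\|_{H^2}+\|\dot\phi\|\le C$, so $g$ is admissible. Also $\|g\|_4\le C+\|\psi\|_4$. Let $J=|g\ra\la\phi|$, so that $\la q\gamma_\Psi\phi,\psi\ra=\la J_1\ra$. Then $\dot J+i[h,J]=i|q(A+b\rho)\psi\ra\la\phi|$, and the expectation of this operator is $O(\cT)$. Next, $\la[u_1,J_1]\ra=\la\phi,ug\ra+O(\cT)$. Since $J_1=q_1J_1p_1$, \eqref{basic} gives $\la J_1Z_{12}\ra=O(\cD)$.

It remains to compute $\la Z_{12}J_1\ra$. We split $\Psi=p_1p_2\Psi+\Psi^\perp$ on both sides.
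\begin{itemize}
\item The term with $p_1p_2\Psi$ on both sides vanishes, since $p_2Z_{12}p_2=0$.
\item The functions $p_1v_{12}\,g\otimes\phi$ and $p_2v_{12}\,g\otimes\phi$ are bounded in $L^2$. Hence so is $Z_{12}\,g\otimes\phi-q_1q_2v_{12}\,g\otimes\phi$. Lemma \ref{pair}(c) gives
\[
\la\Psi^\perp,Z_{12}J_1p_1p_2\Psi\ra=\Pi(\sigma_g)+O(\cD).
\]
\item The term $\la p_1p_2\Psi,Z_{12}J_1\Psi^\perp\ra$ is the conjugate of $\la\Psi^\perp,(J_1^*\tilde s)\otimes\chi\ra$. Since $\|J_1^*\tilde s\|\le C\|s\|_\op\le C$, it is $O(\cD)$ by Lemma \ref{pair}(c).
\item We have $J_1\Psi^\perp=J_1q_2\Psi$. By $H^{1/2}\subset L^4$ and \eqref{half},
\[
\|\sqrt{v_{12}}J_1q_2\Psi\|^2\le\la q_2\Psi,(v*|g|^2)(x_2)\,q_2\Psi\ra\le C\|g\|_4^2\,\cD .
\]
So $\la\Psi^\perp,Z_{12}J_1\Psi^\perp\ra=O((1+\|g\|_4)\cD)$.
\end{itemize}
Adding the contributions proves (b).

\paragraph{Proof of (c).} Write $\kappa=\kappa_g$ and $B=B^{\tilde\kappa}_{12}$. The bound $\|\kappa\|\le C$ is part of Lemma \ref{kernels}. By \eqref{split} and symmetry,
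\begin{multline*}
\dt\Pi(\kappa)=\Pi(\dot\kappa)+i\Pi((h_1+h_2)\kappa)+2i\la[u_1,B]\ra\\
+\frac i{N-1}\la[Z_{12},B]\ra+2i\,\frac{N-2}{N-1}\la[Z_{13},B]\ra .
\end{multline*}

\emph{The term $\Pi(\dot\kappa)$.} By symmetry, $\Pi(\dot\kappa)=2\Pi(\kappa')$ with $\kappa'$ as in Lemma \ref{kernels}(c). We write
\[
\Pi(\kappa')=\la\Lambda_1\Xi,S_{\Lambda_1^{-1}\tilde\kappa'}\Psi\ra+\la S_{\Lambda_1\tilde k}\Psi,S_{\Lambda_1^{-1}\tilde\kappa'}\Psi\ra .
\]
Both terms are $O(\cD)$, by \eqref{half}, Lemma \ref{pair}(a) and Lemma \ref{kernels}(b), (c).

\emph{The one-particle terms.} The operator $h_1+h_2-G^{-1}$ is bounded. By Lemma \ref{pair}(b), $\Pi((h_1+h_2)\kappa)=-\Pi(\sigma_g)+O(\cD)$. By Lemma \ref{cancel}, $\|u_1\Psi\|\le\|u\phi\|+C\sqrt\alpha\le C\sqrt\cD$. Since $\|B^*\Psi\|\le C\sqrt\alpha$ and $\la u_1B\ra=\la u_1\Psi,S_{\tilde\kappa}\Psi\ra$, we get $\la[u_1,B]\ra=O(\cD)$.

\emph{The terms $BZ_{1j}$.} For $j=2,3$, \eqref{basic} gives $|\la BZ_{1j}\ra|\le\|B^*\Psi\|\,\|p_1Z_{1j}\Psi\|\le C\cD$.

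\emph{The term $Z_{12}B$.} By \eqref{basic} and Lemma \ref{kernels}(a),
\[
\la Z_{12}B\ra=\la s,\tilde\kappa\ra\|\chi\|^2+\la\Psi^\perp,Z_{12}\,\tilde\kappa\otimes\chi\ra=-\la s,G\sigma_g\ra+O\big(1+\sqrt\cD\ln N\big).
\]
After division by $N-1$, Lemma \ref{cancel} turns this into $-\la\phi,ug\ra+O(\cD)$.

\emph{The term $Z_{13}B$.} We split the left factor as $\Psi=p_1p_3\Psi+(1-p_1p_3)\Psi$. We have $p_1p_3Z_{13}=p_1p_3v_{13}q_1q_3$ and $B=q_1q_2B$. Also $\|\sqrt{v_{13}}B\|_\op\le C\sup_x\|\tilde\kappa(x,\cdot)\|\le C$. Hence
\[
|\la p_1p_3\Psi,Z_{13}B\Psi\ra|=|\la p_1p_3q_2\Psi,v_{13}Bq_3\Psi\ra|\le C\alpha .
\]
The function $Z_{13}(1-p_1p_3)\Psi$ is symmetric in $x_2,x_4,\dots,x_N$. In the remaining term we may thus replace $B$ by $S'=\frac1{N-2}\sum_{j\ne1,3}B^{\tilde\kappa}_{1j}$. The proof of Lemma \ref{pair}(a), carried out at fixed $x_1$ and $x_3$, gives
\[
\int|S'\Psi|^2dx_2\,dx_4\cdots dx_N\le\|\tilde\kappa(x_1,\cdot)\|^2\Big(\frac{\|\chi(x_3,\cdot)\|^2}{N-2}+\|(q_4\chi)(x_3,\cdot)\|^2\Big).
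\]
Multiply by $1+v_{13}$ and integrate, first in $x_1$ and then in $x_3$. This yields $\|S'\Psi\|_{(3)}^2\le C(\alpha+1/N)$. By \eqref{basic}, the remaining term is $O(\cD)$. \qed

\subsection{Energy estimates}\label{secen}

We prove Lemma \ref{energy}. The operator $-\Delta+A+v*\rho-q(-\Delta)q$ is bounded. Its expectations in $\gamma_\Psi$ and in $p$ therefore differ by $O(\cT)$. Expanding $\la Z_{12}\ra$, we obtain
\begin{equation}\label{en1}
X=\|\nabla_1q_1\Psi\|^2+\operatorname{Re}\Pi(s)+\tfrac12\la\Psi^\perp,Z_{12}\Psi^\perp\ra+\tfrac12\la\phi,u\phi\ra+O(\cT).
\end{equation}
By the definition of $\Xi$ and the symmetry of $\tilde k$,
\[
\|\nabla_1q_1\Psi\|^2=\|\nabla_1\Xi\|^2+\operatorname{Re}\Pi\big((-\Delta_1-\Delta_2)\tilde k\big)-\|\nabla_1S_{\tilde k}\Psi\|^2 .
\]
Since $[\Delta,q]$ is bounded, $\|(-\Delta_1-\Delta_2)\tilde k+\tilde s\|\le C$. By Lemma \ref{pair}(b), the middle term is thus $-\operatorname{Re}\Pi(s)+O(\alpha+1/N)$. The same bound and Lemma \ref{kernels}(a) give $2\|\nabla_1\tilde k\|^2=\la s,Gs\ra+O(1)$. Lemmas \ref{pair}(a), \ref{kernels}(b) and \ref{cancel} then show that
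\[
\|\nabla_1S_{\tilde k}\Psi\|^2=\frac{\la s,Gs\ra}{2(N-1)}+O(\alpha+1/N)=\tfrac12\la\phi,u\phi\ra+O(\alpha+\eta_N).
\]
Inserting this into \eqref{en1}, we arrive at
\[
X=\|\nabla_1\Xi\|^2+\tfrac12\la\Psi^\perp,Z_{12}\Psi^\perp\ra+O(\cT+\eta_N).
\]
Finally, $Z_{12}-v_{12}$ is bounded and $\|\sqrt{v_{12}}(\Psi^\perp-q_1q_2\Psi)\|^2\le C\alpha$. Hence
\[
\tfrac12\cV-C\alpha\le\la\Psi^\perp,Z_{12}\Psi^\perp\ra\le2\cV+C\alpha ,
\]
and both inequalities of Lemma \ref{energy} follow. \qed

\begin{thebibliography}{99}

\bibitem{BdOS} N. Benedikter, G. de Oliveira and B. Schlein, \emph{Quantitative derivation of the Gross-Pitaevskii equation}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{BK} C. Brennecke and W. Kroschinsky, \emph{Derivation of the Gross-Pitaevskii dynamics through renormalized excitation number operators}, arXiv:2407.10650.

\bibitem{BS} C. Brennecke and B. Schlein, \emph{Gross-Pitaevskii dynamics for Bose-Einstein condensates}, Anal. PDE 12 (2019).

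\bibitem{CCS} C. Caraci, S. Cenatiempo and B. Schlein, \emph{Bose-Einstein condensation for two dimensional bosons in the Gross-Pitaevskii regime}, J. Stat. Phys. 183 (2021).

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, Amer. Math. Soc. (2003).

\bibitem{CLS} L. Chen, J. O. Lee and B. Schlein, \emph{Rate of convergence towards Hartree dynamics}, J. Stat. Phys. 144 (2011).

\bibitem{CDL} G. Crippa and C. De Lellis, \emph{Estimates and regularity results for the DiPerna-Lions flow}, J. Reine Angew. Math. 616 (2008).

\bibitem{ESY} L. Erd\H os, B. Schlein and H.-T. Yau, \emph{Rigorous derivation of the Gross-Pitaevskii equation with a large interaction potential}, J. Amer. Math. Soc. 22 (2009).

\bibitem{GA} M. Girardeau and R. Arnowitt, \emph{Theory of many-boson systems: pair theory}, Phys. Rev. 113 (1959).

\bibitem{GH} M. Griesemer and M. Hofacker, \emph{From short-range to contact interactions in two-dimensional many-body quantum systems}, arXiv:2103.06834.

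\bibitem{JLP} M. Jeblick, N. Leopold and P. Pickl, \emph{Derivation of the time dependent Gross-Pitaevskii equation in two dimensions}, Comm. Math. Phys. 372 (2019), arXiv:1608.05326.

\bibitem{KSS} K. Kirkpatrick, B. Schlein and G. Staffilani, \emph{Derivation of the two-dimensional nonlinear Schr\"odinger equation from many body quantum dynamics}, Amer. J. Math. 133 (2011).

\bibitem{KT} H. Koch and N. Tzvetkov, \emph{On the local well-posedness of the Benjamin-Ono equation in $H^s(\R)$}, Int. Math. Res. Not. (2003).

\bibitem{LT} J. Lee and A. Triay, \emph{Gross-Pitaevskii dynamics for almost-bosonic anyons}, arXiv:2612.16663.

\bibitem{LSSY} E. H. Lieb, R. Seiringer, J. P. Solovej and J. Yngvason, \emph{The Mathematics of the Bose Gas and its Condensation}, Birkh\"auser (2005).

\bibitem{LSY} E. H. Lieb, R. Seiringer and J. Yngvason, \emph{A rigorous derivation of the Gross-Pitaevskii energy functional for a two-dimensional Bose gas}, Comm. Math. Phys. 224 (2001).

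\bibitem{P1} P. Pickl, \emph{A simple derivation of mean field limits for quantum systems}, Lett. Math. Phys. 97 (2011).

\bibitem{P3} P. Pickl, \emph{Derivation of the time dependent Gross-Pitaevskii equation with external fields}, Rev. Math. Phys. 27 (2015).

\bibitem{R} L. Reichmann, \emph{Dynamics of two-dimensional Bose gases in the focusing case}, arXiv:2610.33212.

\bibitem{S} B. Simon, \emph{A canonical decomposition for quadratic forms with applications to monotone convergence theorems}, J. Funct. Anal. 28 (1978).

\end{thebibliography}
\end{document}
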